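\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prp}{Proposition}[section]
\newtheorem{lmm}[prp]{Lemma}
\newtheorem{crl}[prp]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}
\newtheorem{rmk}[prp]{Remark}

\def\ov#1{\overline{#1}}
\def\wt#1{\widetilde{#1}}
\def\lr#1{\langle#1\rangle}
\def\blr#1{\big\langle#1\big\rangle}
\def\lra{\longrightarrow}
\def\C{\mathbb C}\def\Q{\mathbb Q}\def\T{\mathbb T}\def\Z{\mathbb Z}
\def\cB{\mathcal B}\def\cF{\mathcal F}\def\cM{\mathcal M}
\def\cS{\mathcal S}\def\cT{\mathcal T}
\def\fB{\mathfrak B}\def\fM{\mathfrak M}
\def\al{\alpha}\def\be{\beta}\def\ga{\gamma}\def\de{\delta}\def\ep{\epsilon}
\def\ka{\kappa}\def\la{\lambda}\def\om{\omega}\def\si{\sigma}\def\ze{\zeta}
\def\De{\Delta}\def\Ga{\Gamma}\def\Si{\Sigma}\def\Th{\Theta}
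\def\ch{\textnormal{ch}}\def\td{\textnormal{td}}\def\ev{\textnormal{ev}}
\def\GW{\textnormal{GW}}\def\pt{\textnormal{pt}}\def\st{\textnormal{st}}
\def\vir{\textnormal{vir}}\def\ord{\textnormal{ord}}\def\w{\textnormal{w}}

\begin{document}

\title{Bend-and-Break for Gromov-Witten Invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Mori's bend-and-break produces rational curves in a projective manifold from sufficiently mobile curves of higher genus. We establish a counterpart for the Gromov-Witten invariants of arbitrary compact symplectic manifolds of dimension at least~6. If an invariant of genus $g\ge1$ with even-degree insertions, at least $10g$ of which are points, is nonzero, then the manifold is uniruled. More generally, a nonzero invariant with enough insertions of high degree forces a nonzero genus~0 invariant through one of them. The proof uses cyclic covers of large prime degree, branched at the constrained points, and the integrality of an orbifold index.
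\end{abstract}

\tableofcontents

\section{Introduction}
\label{intro_sec}

A degree~$A$ map from a smooth genus~$g$ curve to a projective manifold~$X$ of complex dimension~$n$ can be deformed with one point held fixed if $\lr{c_1(X),A}>ng$. Such a deformation eventually breaks off a rational curve through that point. This is Mori's bend-and-break~\cite{Mori}; combined with the Frobenius morphism, it leads to the uniruledness criterion of~\cite{MM}. By \cite{Kollar,Ruan}, a projective manifold is uniruled if and only if it has a nonzero genus~0 Gromov-Witten invariant of nonzero degree with a point insertion. The latter property is the definition of uniruledness in symplectic birational geometry~\cite{HLR}. Neither the rigidity lemma behind bend-and-break nor the Frobenius morphism is available for a non-integrable almost complex structure. We show that higher-genus curves through sufficiently many points nevertheless force uniruledness, with no positivity or integrability assumption on the target; see Theorems~\ref{pt_thm} and~\ref{main_thm}.

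Throughout, $(X,\om)$ is a compact connected symplectic manifold of real dimension $2n\ge6$ and $J$ is an $\om$-tame almost complex structure. Classes in $H^*(X)$ are rational and homogeneous, and $\pt\in H^{2n}(X)$ is the Poincar\'e dual of a point. For $g,k\in\Z^{\ge0}$ and $A\in H_2(X;\Z)$, the moduli space $\ov\fM_{g,k}(X,A)$ of stable $J$-holomorphic maps carries a virtual class of complex dimension
\begin{equation}\label{dim_e}
\lr{c_1(X),A}+(n-3)(1-g)+k.
\end{equation}
Let $\ev_i$ be the evaluation map and $L_i$ the cotangent line bundle at the $i$-th marked point, and let $\psi_i=c_1(L_i)$. The \textsf{GW-invariants} of $(X,\om)$ are the numbers
\begin{equation}\label{GW_e}
\GW_{g,A}^X(\tau_{b_1}\al_1,\ldots,\tau_{b_k}\al_k)
=\bigg\langle\prod_{i=1}^k\psi_i^{b_i}\ev_i^*\al_i,\big[\ov\fM_{g,k}(X,A)\big]^{\vir}\bigg\rangle,
\qquad \al_i\in H^*(X),~b_i\in\Z^{\ge0}.
\end{equation}
If all $b_i=0$, we call the invariant \textsf{primary} and omit~$\tau_0$. The manifold $(X,\om)$ is \textsf{uniruled} if $\GW_{0,B}^X(\pt,\be_2,\ldots,\be_\ell)\neq0$ for some $B\neq0$ and $\be_j\in H^*(X)$.

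\begin{thm}\label{pt_thm}
Suppose $(X,\om)$ is a compact connected symplectic manifold of real dimension $2n\ge6$, $A\neq0$, and the invariant~\eqref{GW_e} is nonzero. Suppose $m\ge1$ of the classes~$\al_i$ equal~$\pt$ and $s$ of them have odd degree. If
\begin{equation}\label{ptcond_e}
\min(n-2,8)\cdot m\ge 10g+s,
\end{equation}
then $(X,\om)$ is uniruled.
\end{thm}

With even-degree insertions, $10g$ points thus suffice for every $n\ge3$, and $5g/4$ points suffice for $n\ge10$. As in Mori's argument, the rational curves meet the constraints. The next theorem makes this precise for constraints other than points.

\begin{dfn}\label{free_dfn}
A class $\al\in H^*(X)$ is \textsf{sphere-free} if
$$\GW_{0,B}^X(\al\be_1,\be_2,\ldots,\be_\ell)=0
\qquad\forall~B\neq0,~\ell\ge1,~\be_1,\ldots,\be_\ell\in H^*(X).$$
The \textsf{weight} of a class $\al$ is
$$\w(\al)=\ep_n\big(\deg\al-n-2\big),\qquad\hbox{where}\quad \ep_n=\min\big(1,8/(n-2)\big).$$
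\end{dfn}

\begin{thm}\label{main_thm}
Suppose $(X,\om)$ is a compact connected symplectic manifold of real dimension $2n\ge6$, $A\neq0$, and the invariant~\eqref{GW_e} is nonzero. Let $s$ be the number of the classes~$\al_i$ of odd degree. If $\al_1,\ldots,\al_m$ are sphere-free for some $m\ge1$, then
\begin{equation}\label{main_e}
g\ge1\qquad\hbox{and}\qquad \w(\al_1)+\ldots+\w(\al_m)\le 10g+s-2.
\end{equation}
\end{thm}

The class $\pt$ is sphere-free if and only if $(X,\om)$ is not uniruled, and $\w(\pt)=\min(n-2,8)$. Thus, Theorem~\ref{main_thm} implies Theorem~\ref{pt_thm}. For counts of curves through points only, the hypothesis can be put in the same form as Mori's.

\begin{crl}\label{c1_crl}
If $g\ge1$, $\lr{c_1(X),A}\ge7ng$, and $\GW_{g,A}^X(\pt,\ldots,\pt)\neq0$, then $(X,\om)$ is uniruled. In particular, every point of~$X$ lies on a non-constant $J$-holomorphic sphere for every $\om$-tame~$J$.
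\end{crl}

\begin{proof}
By~\eqref{dim_e}, the number~$m$ of points satisfies $(n-1)m\ge(6n+3)g$. Thus, $m\ge10g$ if $n=3$ and $m\ge6g$ if $n\ge4$. In both cases, \eqref{ptcond_e} holds with $s=0$.
\end{proof}

\begin{rmk}\label{prior_rmk}
We know of two earlier results in this direction. If the complex structure of the domain is fixed, the composition law reduces the genus to~0; see \cite[Section~7]{Lu}. This does not apply to~\eqref{GW_e}, where the domain varies. In real dimension~4, a connected embedded symplectic surface on which $c_1$ is positive, other than an exceptional sphere, forces the manifold to be a blowup of a rational or ruled surface; see \cite{McDuff,Liu,OO,MS}. By~\eqref{dim_e}, this corresponds to genus~$g$ curves through at least $g$ points. The proof rests on Seiberg-Witten theory. Theorem~\ref{pt_thm} is an analogue of this result, with a larger constant, in all higher dimensions.
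\end{rmk}

\begin{rmk}\label{rel_rmk}
Tehrani and Zinger \cite[Theorem~1]{TZ} show that, for $n\neq4$ and $A\neq0$, the primary invariants~\eqref{GW_e} equal the basic invariants relative to a $(g,A)$-hollow hypersurface~$V$, divided by $(A\cdot V)!$. Donaldson hypersurfaces of large degree are hollow. For primary insertions and $n\neq4$, the hypothesis of Theorem~\ref{pt_thm} can therefore be checked with the relative counts that extend the construction of~\cite{CM} to positive genera.
\end{rmk}

\begin{rmk}\label{limits_rmk}
We do not expect the constants in~\eqref{ptcond_e} to be optimal. We know of no non-uniruled manifold with $n\ge3$ that has a nonzero invariant of nonzero degree with even one point insertion, and our argument does not decide whether one exists. It also gives no bound on the area of the spheres in terms of $g$ and~$\om(A)$ alone.
\end{rmk}

To prove Theorem~\ref{main_thm}, we take a minimal counterexample and pass to the cyclic covers of its curves of a large prime degree~$p$, branched at the $m$~constrained points. These covers form twisted sectors of a moduli space of maps of degree~$pA$. We construct K-theory classes on this space whose indices receive contributions from these sectors only. If \eqref{main_e} fails, the contributions have too many powers of~$p$ in their denominators for the indices to be integers.

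Deriving restrictions on fixed loci from the integrality of an index goes back to~\cite{AB}. The use of $p$-fold covers of spheres as a Frobenius-like operation underlies the quantum Steenrod operations of \cite{Fukaya,SW}. Kawasaki's formula is applied to moduli spaces of genus~0 stable maps, with Adams operations accounting for multiple covers, in~\cite{GT}. We review the needed properties of GW-invariants and of the global Kuranishi charts of \cite{AMS,HS} in Section~\ref{review_sec}, and prove Theorem~\ref{main_thm} in Section~\ref{proof_sec}.

\section{Review of GW-invariants}
\label{review_sec}

We use the virtual classes defined by the global Kuranishi charts of~\cite{HS}; a parallel construction is given in~\cite{AMS}. They are compatible with forgetting marked points and with cutting nodes; see \cite{AMS,Hirschi}.

\subsection{Monomials and graphs}
\label{mon_subs}

Let $\pi$ be the projection of the universal curve over $\ov\fM_{g,k}(X,A)$, $u$ the universal map, and $\om_{\log}$ the relative dualizing sheaf twisted by the marked points. For $a\in\Z^{\ge0}$ and $\be\in H^*(X)$, let
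$$\ka_a(\be)=\pi_*\big(c_1(\om_{\log})^a\,u^*\be\big);$$
this class has degree $2a+\deg\be-2$. A \textsf{monomial} is a class of the form
\begin{equation}\label{mon_e}
\eta=\prod_{i=1}^k\psi_i^{b_i}\ev_i^*\al_i\cdot\prod_{j=1}^{\ell}\ka_{a_j}(\be_j).
\end{equation}
We call the $\al_i$ and the $\be_j$ its \textsf{insertions}, and its pairing with the virtual class its \textsf{integral}.

Suppose $A\neq0$. Let $f$ be the morphism forgetting the $k$-th point and $D_i$ the divisor where this point collides with the $i$-th point. For $a,b\ge1$ and distinct $i,i'<k$,
\begin{gather*}
\psi_i^b=f^*\psi_i^b+D_i\,f^*\psi_i^{b-1},\qquad \psi_kD_i=D_iD_{i'}=0,\\
\ka_0(\be)=f^*\ka_0(\be),\qquad \ka_a(\be)=f^*\ka_a(\be)+\psi_k^{a-1}\ev_k^*\be.
\end{gather*}
These relations have two consequences.
\begin{enumerate}[label=(F\arabic*),leftmargin=*]
\item\label{F1} The integral of~\eqref{mon_e} is a linear combination of integrals of monomials on $\ov\fM_{g,k-1}(X,A)$. In each of them, the insertion at the $i$-th point is a multiple of~$\al_i$, and the number of odd insertions is at most that of~$\eta$.
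\item\label{F2} The integral of~\eqref{mon_e} is a linear combination of invariants~\eqref{GW_e} with at least $k$ marked points. In each of them, the insertion at the $i$-th point is a multiple of~$\al_i$ for $i\le k$.
\end{enumerate}

By a \textsf{graph}~$\Ga$ we mean a connected graph with legs whose vertices~$v$ are labeled by genera~$g_v$ and degrees $A_v\in H_2(X;\Z)$. Its genus is $b_1(\Ga)+\sum g_v$. Let $k_v$ be the number of legs and half-edges at~$v$, and let
$$\ov\fM_{\Ga}\subset\prod_v\ov\fM_{g_v,k_v}(X,A_v)$$
be the subspace where the two evaluation maps of every edge agree. A monomial on~$\Ga$ is a product~$\eta$ of monomials on the factors. The compatibility with cutting nodes gives
\begin{equation}\label{split_e}
\blr{\eta,[\ov\fM_{\Ga}]^{\vir}}
=\bigg\langle\eta\prod_{\textnormal{edges}\,\{h,h'\}}\!\!(\ev_h\times\ev_{h'})^*\De,~
\prod_v\big[\ov\fM_{g_v,k_v}(X,A_v)\big]^{\vir}\bigg\rangle,
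\end{equation}
where $\De\in H^{2n}(X^2)$ is the Poincar\'e dual of the diagonal.

\subsection{Kuranishi charts}
\label{chart_subs}

Let $\fB$ be a smooth complex Artin stack of marked nodal curves with an action of a fixed finite cyclic group, possibly trivial. Let $\fM$ be a compact open subspace of the space of stable invariant $J$-holomorphic maps from these curves to~$X$. The charts for~$\fM$ that we use are built from the following data.

A compact Lie group~$G$ acts on a complex orbifold~$\cF$ of \textsf{framed curves}, which has a $G$-invariant holomorphic submersion to~$\fB$. Consider pairs consisting of a framed curve and a smooth invariant map~$u$ from it, close to~$\fM$. Over the space of such pairs, there are finite-rank $G$-vector bundles $W$ and~$Q$, an equivariant homomorphism~$\nu$ from~$W$ to the invariant $u^*TX$-valued $(0,1)$-forms, and an equivariant section~$\phi$ of~$Q$. They satisfy the following conditions.
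\begin{enumerate}[label=(C\arabic*),leftmargin=*]
\item\label{C1} The linearization of $\bar\partial_Ju-\nu(w)$ in $(u,w)$ is surjective along~$\fM$.
\item\label{C2} For each curve and map, the zero set of~$\phi$ in the space of framings is a single free $G$-orbit, cut out transversely.
\end{enumerate}
Let $\cT$ be the quotient by~$G$ of the space of solutions of $\bar\partial_Ju=\nu(w)$ near~$\fM$. Then $\fM$ is the zero set of the section $(w,\phi)$ of $W\oplus Q\lra\cT$. The virtual class is the cap product of $[\cT]$ with the pullback of the Thom class by this section.

In the chart of~\cite{HS} for $\ov\fM_{g,k}(X,A)$, a framing is a map to a projective space. The bundle~$W$ is built from holomorphic sections of bundles pulled back by $u$ and the framing, so that the perturbed equation is the Cauchy-Riemann equation of an auxiliary almost complex manifold. By the gluing theorem, the projection of the solution space to~$\cF$ is a topological submersion. After a stabilization, $\cT$ is a smooth orbifold, and $T\cT-(W\oplus Q)$ has a stable complex structure with K-theory class
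\begin{equation}\label{Tvir_e}
T^{\vir}=\pi_!u^*TX+T\fB;
\end{equation}
see \cite{AMS,HS}. Here $\pi_!$ is the index of the fiberwise $\bar\partial$-operator and $T\fB$ is the class of the tangent complex. All other charts below come from this one by base change, by taking fixed loci, or by the doubling in the next paragraph. The gluing theorem applies to them because the gluing construction is equivariant.

Two such charts for the same~$\fM$ define the same virtual class. We recall the argument of \cite{AMS,HS}. The data
$$\cF_1\times_{\fB}\cF_2,\qquad G_1\times G_2,\qquad (W_1\oplus W_2,\nu_1+\nu_2),\qquad (Q_1\oplus Q_2,\phi_1\oplus\phi_2)$$
define a third chart. By \ref{C1} for the first chart and \ref{C2} for the second, the equations $w_2=0$ and $\phi_2=0$ are transverse. Their solution space is a principal $G_2$-bundle over the solution space of the first chart. Thus, the third chart defines the same class as the first and, by symmetry, as the second. All three are oriented by~\eqref{Tvir_e}, with $\pi_!u^*TX$ replaced by its invariant part.

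\subsection{Twisted sectors}
\label{sector_subs}

Consider pairs $(u\!:\Si'\lra X,\ga)$ consisting of an element of $\ov\fM_{g',m}(X,A')$ and an automorphism of it. A node of~$\Si'$ is \textsf{balanced} if its $\ga$-orbit can be smoothed equivariantly. If no power of~$\ga$ exchanges its branches, this means that its stabilizer acts on the two tangent lines by inverse characters. A \textsf{sector}~$\cS$ is the space of all pairs with a given deformation type of $(\Si',\ga)$ and given degrees on the parts of~$\Si'$ separated by the unbalanced nodes. We include the case $\ga=1$.

The sectors are the zero sets of the induced section on the inertia orbifold of~$\cT$. They inherit charts as in Section~\ref{chart_subs}. If $\ga$ corresponds to $h\in G$, we replace $\cF$, $W$, and~$Q$ by their $h$-fixed parts and $G$ by the centralizer of~$h$. Conditions \ref{C1} and~\ref{C2} persist, since taking invariants is exact. For an orbifold K-theory class~$V$ with $\ga$-eigenbundles~$V_{\mu}$ on a sector, let
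$$\ch_{\ga}(V)=\sum_{\mu}\mu\,\ch(V_{\mu}).$$
Let $T_{\cS}$ and $N_{\cS}$ be the fixed and moving parts of~$T^{\vir}$. By Kawasaki's index theorem~\cite{Kawasaki}, the index of~$V$ defined by the stable complex structure, as in~\cite{AMS}, is
\begin{equation}\label{Kaw_e}
\chi(V)=\sum_{\cS}\bigg\langle\frac{\ch_{\ga}(V)\,\td(T_{\cS})}{\ch_{\ga}(\la_{-1}N_{\cS}^*)},[\cS]^{\vir}\bigg\rangle\in\Z\,,
\end{equation}
where $\la_{-1}$ is the alternating sum of the exterior powers. The same formula holds on the product of the moduli space with a complex torus.

We call a sector \textsf{tame} if no power of~$\ga$ exchanges the branches of a node for any $(\Si',\ga)$ of its deformation type. A \textsf{stratum}~$\cS_{\Ga}$ of a tame sector is obtained by specifying a $\ga$-invariant set of nodes that contains all unbalanced ones, together with the degrees of the resulting pieces. The quotient $\Si=\Si'/\ga$ is a nodal curve. The images of the specified nodes cut it into connected curves~$\Si_v$. A power of~$\ga$ that is trivial on one branch of a balanced node is trivial on the other. Thus, every connected piece of~$\Si'$ over~$\Si_v$ is an admissible cyclic cover of~$\Si_v$. We mark $\Si_v$ by the images of the marked points, the specified nodes, and the remaining smooth branch points, and include an ordering of these points in the data of the stratum. This gives a graph~$\Ga$ and a map
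$$q\!:\cS_{\Ga}\lra\ov\fM_{\Ga}.$$
Let $\fB_{\Ga}$ be the stack of the domains $(\Si',\ga)$ with these choices. Up to finitely many choices of gluing, it is a product of stacks of admissible covers. It is therefore smooth, and its morphism to the stack of curves of type~$\Ga$ is proper, flat, and quasi-finite~\cite{ACV}. Denote the degree of this morphism by $d_{\Ga}\in\Q$.

\begin{lmm}\label{strata_lmm}
For every stratum of a tame sector, $q_*[\cS_{\Ga}]^{\vir}=d_{\Ga}[\ov\fM_{\Ga}]^{\vir}$.
\end{lmm}

\begin{proof}
Invariant $J$-holomorphic maps from~$\Si'$ are the same as $J$-holomorphic maps from~$\Si$. Stability upstairs implies stability downstairs by the Riemann-Hurwitz formula. An unstable constant component of~$\Si'$ with stable image is a sphere whose two nodes are exchanged by a power of~$\ga$. Contracting it would contradict tameness. Thus, $\cS_{\Ga}$ is the base change of $\ov\fM_{\Ga}$ to~$\fB_{\Ga}$.

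The space $\cS_{\Ga}$ has two charts over~$\fB_{\Ga}$. The first is the base change of the chart of the sector and defines $[\cS_{\Ga}]^{\vir}$. The second is the base change of the chart for the maps from~$\Si$, with the perturbations pulled back to~$\Si'$. The holomorphic sections entering its construction can be computed on~$\Si'$ as invariant sections, so its data make sense for all smooth invariant maps from~$\Si'$. It satisfies~\ref{C1}, because the kernel and cokernel of the linearized operator on~$\Si$ are the invariant parts of those on~$\Si'$. The orbifold~$\cT$ of the second chart maps properly, with degree~$d_{\Ga}$, to that of the chart for~$\ov\fM_{\Ga}$, and its bundle and section are the pullbacks. This gives the claim for the second chart. By Section~\ref{chart_subs}, the two charts define the same class.
\end{proof}

A class on a tame sector is \textsf{tautological} if it is a $\C$-linear combination of push-forwards, from strata~$\cS_{\Ga}$, of classes $q^*\eta$ with $\eta$ a monomial on~$\Ga$. The same definition, with $X$ a point, applies to the sectors of the Deligne-Mumford space~$\ov\cM_{g',m}$. The $\psi$- and $\ka$-classes of~$\Si'$ are rational combinations of monomials of~$\Si$. The usual excess intersection and comparison formulas thus show that tautological classes form a ring, and that they are preserved by pullback under the stabilization morphism
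$$\st\!:\ov\fM_{g',m}(X,A')\lra\ov\cM_{g',m}.$$

\begin{lmm}\label{GRR_lmm}
Let $\xi\in K(X)$ and $a\in\Z$. On a tame sector, the Chern characters of the $\ga$-eigenbundles of $L_i$, $T^{\vir}$, and $\pi_!(\om_{\log}^a\otimes u^*\xi)$ are tautological. The insertions that occur are products of components of $\ch(\xi)$ and $\ch(TX)$.
\end{lmm}

\begin{proof}
An invariant connection gives a fiberwise holomorphic structure on the pullback by~$u$ of a complex vector bundle on~$X$. The classes in question are thus pulled back from the smooth algebraic stack of curves with a cyclic action and with equivariant vector bundles. There the equivariant Grothendieck-Riemann-Roch formula~\cite{Toen} applies to the universal curve, as in \cite{Mumford,CG,Tseng}. It gives three kinds of terms. The first are fiber integrals of products of $c_1(\om_{\log})$ and Chern characters. The second are products of $\psi$-classes and Chern characters at the marked points and ramification points. The third are such products pushed forward from the nodal loci. All three are tautological. The class~$T\fB$ in~\eqref{Tvir_e} is covered as well, since it differs from $-\pi_!\om_{\log}^{-1}$ by the push-forward of the smoothing line bundle from the nodal locus.
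\end{proof}

The lemma also holds, with the same proof, for $\xi\in K(X\times\T)$ with $\T$ a torus and with insertions in $H^*(X\times\T)$. The non-equivariant genus~0 case of this computation is carried out for global Kuranishi charts in \cite[Appendix~A]{Cai}.

\section{Proof of Theorem~\ref{main_thm}}
\label{proof_sec}

The sphere-free classes span a graded ideal $I\subset H^*(X)$. We consider monomials~\eqref{mon_e} with a nonempty set of \textsf{distinguished} marked points, whose insertions are required to lie in~$I$. Let $m(\eta)$ be the number of these points, $\w(\eta)$ the sum of the weights of their insertions, and $s(\eta)$ the number of all odd insertions of~$\eta$. We use the same notation for monomials on graphs with distinguished legs.

A monomial~$\eta$ on $\ov\fM_{g,k}(X,A)$ is \textsf{excessive} if $A\neq0$, its integral is nonzero, and
$$\hbox{either}\qquad g=0\qquad\hbox{or}\qquad \w(\eta)>10g+s(\eta)-2.$$
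We show that there are no excessive monomials, which implies Theorem~\ref{main_thm}.

\subsection{A minimal counterexample}
\label{min_subs}

The first lemma is a version for the ideal~$I$ of the descendant criterion for uniruledness in~\cite{HLR}.

\begin{lmm}\label{g0_lmm}
There are no excessive monomials in genus~0.
\end{lmm}

\begin{proof}
By~\ref{F2}, it suffices to show that \eqref{GW_e} vanishes if $g=0$, $A\neq0$, and $\al_1\in I$. We induct on $b=\sum b_i$. The case $b=0$ is Definition~\ref{free_dfn}. We can assume that $\om(A)>0$. By the divisor equation and the inductive assumption, we can also assume that $k\ge3$.

The genus~0 topological recursion relation then expresses the invariant by integrals over two-vertex graphs with $b-1$ factors of~$\psi$. If the vertex carrying~$\al_1$ has nonzero degree, its factor in~\eqref{split_e} vanishes by induction. If it has degree~0, integrating over it inserts a multiple of~$\al_1$ at the other vertex. That vertex has degree~$A$, so its factor vanishes by induction.
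\end{proof}

\begin{lmm}\label{graph_lmm}
Let $\Ga$ be a graph of genus~$g$ with a vertex of nonzero degree. Let $\eta$ be a monomial on~$\Ga$ with nonzero integral and $\w(\eta)>10g+s(\eta)-2$. Then there is an excessive monomial~$\eta_v$ on $\ov\fM_{g_v,k_v}(X,A_v)$ for some vertex~$v$.

If in addition $\Ga$ is a tree, $v$ is its only vertex of nonzero degree, and some component of $\Ga-v$ has at least two distinguished legs, then $m(\eta_v)<m(\eta)$.
\end{lmm}

\begin{proof}
Call a maximal connected subgraph of degree~0 vertices a \textsf{cluster}. Suppose $r\ge1$ edges leave a cluster. All maps in the cluster take the same constant value. Integrating over the cluster in~\eqref{split_e} thus inserts the class $\iota_*\be$ at the other ends of these edges, where $\iota\!:X\lra X^r$ is the diagonal and $\be$ is the product of the insertions of the cluster and an even class.

If the cluster has a distinguished leg, then $\be\in I$. The class $\iota_*\be$ is the product of $\iota_*1$ with the pullback of~$\be$ from any one factor, so $\iota_*\be\in I^{\otimes r}$. In this case, we declare the $r$ outer half-edges to be distinguished. Each term in a K\"unneth expansion of $\iota_*\be$ in $I^{\otimes r}$ has total weight
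$$\ep_n\big(\deg\be+2n(r-1)-r(n+2)\big)=\w(\be)+\ep_n(r-1)(n-2).$$
This is at least the total weight of the distinguished legs of the cluster.

Expand these classes and the remaining diagonals in~\eqref{split_e}, and choose a nonzero term. It is a product of nonzero integrals of monomials~$\eta_v$ over the vertices of nonzero degree. Let $U\neq\emptyset$ be the set of those vertices that have a distinguished leg or half-edge. Multiplying an insertion by another class does not decrease its weight, so
\begin{equation}\label{wsum_e}
\sum_{v\in U}\w(\eta_v)\ge\w(\eta).
\end{equation}

We next show that
\begin{equation}\label{ssum_e}
\sum_{v\in U}s(\eta_v)\le s(\eta)+2\big(|U|-1+b_1(\Ga)\big).
\end{equation}
Contract each cluster to a vertex, and call an edge odd if it carries an odd class in the chosen term. At every vertex, the number of odd half-edges and odd insertions of~$\eta$ together is even. Pair them up at each vertex outside of~$U$. Starting from an odd half-edge at a vertex of~$U$ and following the pairings, we obtain a trail. It ends either at an odd insertion of~$\eta$ outside of~$U$ or at another odd half-edge at a vertex of~$U$. The trails of the second kind are edge-disjoint. They are thus the edges of a graph on the vertex set~$U$ whose first Betti number is at most~$b_1(\Ga)$, and there are at most $|U|-1+b_1(\Ga)$ of them. This establishes~\eqref{ssum_e}.

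If no $\eta_v$ with $v\in U$ were excessive, then \eqref{wsum_e} and~\eqref{ssum_e} would give
$$\w(\eta)\le\sum_{v\in U}\big(10g_v+s(\eta_v)-2\big)
\le10\sum_{v\in U}g_v+2b_1(\Ga)+s(\eta)-2\le10g+s(\eta)-2,$$
contrary to the assumption. Under the additional assumptions, every component of $\Ga-v$ is a cluster with $r=1$. It contributes at most one distinguished point to~$\eta_v$, which gives the last claim.
\end{proof}

Suppose now that an excessive monomial exists. Choose one, $\eta$, for which the triple
\begin{equation}\label{triple_e}
\big(g,\,\om(A),\,m(\eta)\big)
\end{equation}
is lexicographically minimal; this is possible by Gromov's Compactness Theorem. By~\ref{F1}, we can assume that all of its marked points are distinguished. Thus, $\eta$ is given by~\eqref{mon_e} with $k=m\equiv m(\eta)$ and $\al_1,\ldots,\al_m\in I$. Let $s=s(\eta)$; this number is even, because the integral of~$\eta$ is nonzero.

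By Lemma~\ref{g0_lmm}, $g\ge1$. Since every class has weight at most $8\le10g-2$, it follows that $m\ge2$. A factor $\ka_a(\be)$ of degree~0 is a constant, so we can assume that all $\ka$-factors of~$\eta$ have positive degree.

\subsection{Isolating the cyclic covers}
\label{cover_subs}

For an odd prime~$p$, define $g'$ by
\begin{equation}\label{RH_e}
g'-g=(p-1)\big(g-1+m/2\big).
\end{equation}
Since $m\ge2$, we can choose $m$ nonzero elements of $\Z/p$ adding up to~0. Let $\cB$ be the stack of admissible $\Z/p$-covers $C'\lra C$ of stable $m$-marked genus~$g$ curves with these monodromies at the marked points~\cite{ACV}. It is smooth and proper, of dimension $3g-3+m$. A smooth curve has $p^{2g}$ such covers, each with $p$ automorphisms, so
\begin{equation}\label{degB_e}
\deg\big(\cB\lra\ov\cM_{g,m}\big)=p^{2g-1}.
\end{equation}
The curve $C'$ has genus~$g'$ and one point over each marked point. This defines a representable finite immersion
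$$\iota\!:\cB\lra\ov\cM_{g',m},$$
whose normal bundle~$N$ has rank $3(g'-g)$. Let $\si$ be the generator of the deck group and $\ze$ the primitive $p$-th root of unity by which it acts on~$L_1$. For $c=1,\ldots,p-1$, the pairs $(C',\si^c)$ form a union~$\cB_c$ of sectors of $\ov\cM_{g',m}$ isomorphic to~$\cB$.

Call a pair $(C',\ga)$ \textsf{good} if $C'$ underlies an element of~$\cB$ and $\ga$ acts over each irreducible component of~$C$ as a nontrivial power of~$\si$. The power may depend on the component. For a good pair, $\ga$ has order~$p$ and $C'/\ga=C$. A node of~$C'$ is unbalanced exactly when the powers on its two sides differ. Thus, the good pairs without unbalanced nodes are those in $\cB_1,\ldots,\cB_{p-1}$.

\begin{prp}\label{Theta_prp}
There are integers $R\neq0$ and $E\ge0$, depending only on $g$ and~$m$, with the following property. For every odd prime~$p$, there are classes $\Th_t\in K(\ov\cM_{g',m})$, with $t\in\Z$, such that
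\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item $\ch_{\ga}(\Th_t)$ vanishes except on sectors consisting of good pairs, where it is tautological;
\item the degree~0 part of $\ch_{\ga}(\Th_t)$ on~$\cB_c$ equals
$$\ze^{ct}\,R\,\varepsilon_c\,(1-\ze)^{3(g'-g)+E}$$
for a unit $\varepsilon_c\in\Z[\ze]$ independent of~$t$.
\end{enumerate}
\end{prp}

\begin{proof}
Let $D=3g-2+m$. This exceeds the dimension of every sector of~$\cB$. Thus, $\ch_{\ga}(V^D)=0$ on such a sector whenever the trace of~$\ga$ on a fiber of~$V$ is zero.

The automorphisms of a stable marked curve act faithfully on the fiber of the vector bundle $Y=\pi_*\om_{\log}^3$ over $\ov\cM_{g,m}$. The traces of the nontrivial automorphisms form a finite set of algebraic integers that does not contain the rank~$r$ of~$Y$. Choose $P\in\Z[x]$ vanishing on this set with $P(r)\neq0$. We denote the pullback of~$Y$ to~$\cB$ by the same letter.

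Let $H\lra\cB$ be the sum of the $\ze$- and $\ze^{-1}$-eigenbundles of~$\si$ on the Hodge bundle of~$C'$. For a smooth cover, its rank is the dimension of the $\ze$-eigenspace of $H^1(C';\C)$, which is $2g-2+m$. Define
$$V_t=P(Y)^D\,(\la_{-1}H)^D\,L_1^t\in K(\cB),\qquad \Th_t=\iota_*V_t.$$

Let $\ga$ be an automorphism of an element $C'\lra C$ of~$\cB$. If it acts nontrivially on~$C$, then its trace on~$P(Y)$ is zero, and so $\ch_{\ga}(V_t)=0$. Otherwise, $\ga$ acts over each irreducible component of~$C$ as a power of~$\si$. Suppose one of these powers is trivial. Let $Z\subset C$ be a maximal connected subcurve over which $\ga$ is trivial, $h$ its arithmetic genus, and $Z'\subset C'$ its preimage. Let $k\ge1$ be the number of points of~$Z$ that are marked or join~$Z$ to the rest of~$C$.

The cover is totally ramified over these $k$ points. For a joining node, this is because a nontrivial power of~$\si$ fixes its preimages. Thus, $Z'\lra Z$ is an admissible cover of the same kind, with $(g,m)$ replaced by~$(h,k)$. The $\ze^{\pm1}$-eigenspaces of $H^0(Z';\om_{Z'})$ therefore have total dimension $2h-2+k$, which is positive by the stability of~$C$. Extension by zero embeds them into the fiber of~$H$ as $\ga$-invariant vectors. The trace of~$\ga$ on $\la_{-1}H$ is then zero, and again $\ch_{\ga}(V_t)=0$. Thus, $\ch_{\ga}(V_t)$ is supported on the good pairs.

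For a good pair, a $\ga$-invariant deformation of~$C'$ preserves the unbalanced nodes. Over each part of~$C$ separated by their images, $\ga$ and $\si$ generate the same group. The deformation is therefore $\si$-invariant, and $N$ has no $\ga$-fixed part. Moreover, $\ga$ determines~$\si$: it is determined on the part containing the first marked point by its action on~$L_1$, and then on the other parts by balancing at the nodes. Thus, $\iota$ identifies each good sector of~$\cB$ with a sector of~$\ov\cM_{g',m}$. These sectors are tame, since $p$ is odd.

By the Riemann-Roch formula for~$\iota$~\cite{Toen}, $\ch_{\ga}(\Th_t)$ vanishes on all other sectors and equals
$$\ch_{\ga}(V_t)\,\ch_{\ga}(\la_{-1}N^*)$$
on the good ones. Here $N$ is the moving part of $T\ov\cM_{g',m}$ minus the smoothing lines of the unbalanced nodes. The bundle~$H$ is a sum of $\ga$-eigenbundles of the Hodge bundles of the parts of~$C'$ separated by these nodes. By Lemma~\ref{GRR_lmm} with $X$ a point, applied to $C$, $C'$, and these parts, the displayed class is tautological. This establishes~(1).

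On~$\cB_c$, the automorphism acts trivially on~$Y$, by~$\ze^c$ on~$L_1$, and by nontrivial powers of~$\ze$ on $H$ and~$N$. The multiplicities of these eigenvalues are determined by the monodromies. Since $(1-\ze^a)/(1-\ze)$ is a unit of~$\Z[\ze]$ for $p\nmid a$, we obtain~(2) with $R=P(r)^D$ and $E=D(2g-2+m)$.
\end{proof}

\subsection{The index computation}
\label{index_subs}

We first make all insertions of~$\eta$ even. Let $\T=(S^1)^s$, viewed as a complex torus, and assign one of the $s$ standard generators of $H^1(\T)$ to each odd insertion. For an odd insertion~$\al$, let $\wt\al\in H^*(X\times\T)$ be its product with the assigned generator. For an even insertion, let $\wt\al=\al$. Let $\wt\eta$ be the resulting class on $\ov\fM_{g,m}(X,A)\times\T$, and define
$$2e_i=\deg\wt\al_i,\qquad 2d_j=\deg\ka_{a_j}(\wt\be_j)\ge2.$$
After multiplying the insertions by positive integers, we can assume that
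$$\wt\al_i=\ch(\xi_i),\qquad \wt\be_j=\ch(\xi_j')\qquad\hbox{for some}\quad \xi_i,\xi_j'\in K(X\times\T).$$
The number
$$\Lambda=\blr{\wt\eta,[\ov\fM_{g,m}(X,A)]^{\vir}\times[\T]}\in\Q$$
is the integral of~$\eta$ up to sign and so is nonzero. By~\eqref{dim_e},
\begin{equation}\label{degsum_e}
\sum_{i=1}^m(e_i+b_i)+\sum_{j=1}^{\ell}d_j=\lr{c_1(X),A}+(n-3)(1-g)+m+\frac s2\,.
\end{equation}

None of these choices depends on~$p$. Let $p$ be an odd prime that exceeds every~$d_j$ and divides neither~$R$, nor the order of the torsion of $H_2(X;\Z)$, nor the numerator or denominator of~$\Lambda$.

The Adams operation $\Psi^p$ satisfies
$$\Psi^p(F)=F^p+p\,\de(F),$$
where $\de(F)$ is a polynomial in the exterior powers of~$F$ with integer coefficients. On a sector, $\ch_{\ga}(\Psi^pF)$ is obtained from $\ch_{\ga^p}(F)$ by multiplying its part of degree~$2d$ by~$p^d$. On the chart for $\ov\fM_{g',m}(X,pA)\times\T$, define
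\begin{gather*}
F_j=\pi_!\big((\om_{\log}-1)^{a_j}\otimes u^*\xi_j'\big),\\
\Xi_t=\st^*\Th_t\cdot\prod_{i=1}^m(L_i^p-1)^{b_i}\,\ev_i^*\xi_i\cdot\prod_{j=1}^{\ell}\de(F_j).
\end{gather*}
We compute the integers $\chi(\Xi_t)$ by~\eqref{Kaw_e}.

By Proposition~\ref{Theta_prp}(1), only the sectors lying over good pairs can contribute. These sectors are tame. Indeed, a node of~$\Si'$ on a rational tail, or on a chain leading to a marked point, has a preferred branch: the one facing the components not contracted by~$\st$. Every other node lies on a chain, possibly of length zero, over a node of the stabilization~$C'$. Exchanging its branches would exchange the branches of that node of~$C'$, which an automorphism of odd order cannot do.

\begin{lmm}\label{unbal_lmm}
The sectors with an unbalanced node contribute zero to~$\chi(\Xi_t)$.
\end{lmm}

\begin{proof}
Let $\cS$ be such a sector lying over good pairs. By Proposition~\ref{Theta_prp}(1) and Lemma~\ref{GRR_lmm}, its integrand in~\eqref{Kaw_e} is the product of $\prod\ev_i^*\wt\al_i$ and a tautological class. The insertions of the latter are products of the~$\wt\be_j$ and Chern classes of~$X$. Each odd insertion of~$\eta$ is accompanied by its own generator of~$H^1(\T)$, and so occurs exactly once in every term that survives integration over~$\T$.

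By Lemma~\ref{strata_lmm}, the contribution of~$\cS$ is thus a linear combination of integrals of monomials~$\eta'$ on the graphs~$\Ga$ of its strata. With the $m$ original marked points distinguished,
$$m(\eta')=m,\qquad \w(\eta')\ge\w(\eta),\qquad s(\eta')\le s.$$
Each such graph has at least one edge and a vertex of nonzero degree. Its genus is~$g$, because
$$H^1(\Si;\mathcal O)=H^1(\Si';\mathcal O)^{\ga}=H^1(C';\mathcal O)^{\ga}=H^1(C;\mathcal O).$$

Suppose one of these integrals is nonzero. By Lemma~\ref{graph_lmm}, some vertex~$v$ carries an excessive monomial~$\eta_v$. By the minimality of~\eqref{triple_e}, $g_v=g$. Thus, $\Ga$ is a tree and its other vertices have genus~0. Since $g\ge1$, every piece of~$\Si'$ over~$\Si_v$ contains a component not contracted by~$\st$. The covering $\Si'\lra\Si$ therefore has degree~$p$ over~$\Si_v$, and $p\,\om(A_v)\le\om(pA)$. By minimality again, equality holds. All other vertices thus have degree~0.

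Let $Z\subset\Si$ be the subcurve corresponding to a component of $\Ga-v$. We claim that $\st$ contracts no component of~$\Si'$ over~$Z$. Such a component would be a sphere on which $u$ is constant, and so would have at least three special points. Since it is contracted, one of these points attaches an unmarked tree of spheres, on which $u$ is non-constant by stability. This tree would contain a piece of~$\Si'$ over~$\Si_v$. This is impossible, since the whole tree is contracted by~$\st$.

Thus, $Z$ is a genus~0 subcurve of the stable curve~$C$, meeting the rest of~$C$ at one node. It carries at least two of the $m$ marked points. By the last claim of Lemma~\ref{graph_lmm}, $m(\eta_v)<m$. This contradicts the minimality of~\eqref{triple_e}.
\end{proof}

Let $\cS_c$ be the union of the sectors over~$\cB_c$ with no unbalanced nodes. By Lemma~\ref{unbal_lmm}, only $\cS_1,\ldots,\cS_{p-1}$ contribute to~$\chi(\Xi_t)$. Let $\ord$ be the $p$-adic valuation of~$\Q(\ze)$, normalized so that $\ord(p)=1$ and $\ord(1-\ze)=1/(p-1)$.

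\begin{lmm}\label{bal_lmm}
The contribution of $\cS_c$ to $\chi(\Xi_t)$ is $\ze^{ct}Z_c$, where $Z_c\in\Q(\ze)$ is independent of~$t$ and
\begin{equation}\label{ord_e}
\ord(Z_c)=5g-4+\frac s2-\sum_{i=1}^m\Big(e_i+b_i-\frac{n+2}2\Big)+\frac{E}{p-1}\,.
\end{equation}
\end{lmm}

\begin{proof}
For an element of~$\cS_c$, the pair $(\Si',\ga)$ can be smoothed to an element of~$\cB_c$. Thus, $\ga^p=1$, and $\Si'\lra\Si$ is an admissible cover of an $m$-marked genus~$g$ curve with the prescribed monodromies. The induced map from~$\Si$ has degree~$A$, since $H_2(X;\Z)$ has no $p$-torsion. By Lemma~\ref{strata_lmm} and~\eqref{degB_e},
\begin{equation}\label{push_e}
q_*[\cS_c]^{\vir}=p^{2g-1}\big[\ov\fM_{g,m}(X,A)\big]^{\vir}.
\end{equation}

We determine the term of lowest degree in each factor of the integrand; dots denote terms of higher degree. The $p$-th power of~$L_i$ is the pullback of the cotangent line bundle of~$\Si$, so
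$$\ch_{\ga}\big((L_i^p-1)^{b_i}\ev_i^*\xi_i\big)=q^*\big(\psi_i^{b_i}\ev_i^*\wt\al_i\big)+\ldots$$
The sheaf $\om_{\log}$ of~$\Si'$ is the pullback of that of~$\Si$. By the Grothendieck-Riemann-Roch formula, the ordinary Chern character of~$F_j$ on~$\cS_c$ is thus
$$\ch(F_j)=p\,q^*\ka_{a_j}(\wt\be_j)+\ldots$$

The degree~0 part of $\ch_{\ga}(F_j)$ is locally constant on the chart of~$\cS_c$, in which smooth domains are dense. We can thus compute it by the holomorphic Lefschetz formula on a smooth domain. The fixed points are the marked points, where $\ga$ acts trivially on $\om_{\log}$ and $u^*\xi_j'$. Since $(\om_{\log}-1)^{a_j}\otimes u^*\xi_j'$ has rank~0, this degree~0 part vanishes. Therefore, $\ch_{\ga}(F_j)^p$ begins in degree at least $2p>2d_j$. As $\ga^p=1$, we find that
$$\ch_{\ga}\big(\de(F_j)\big)=\frac1p\,p^{d_j}\,p\,q^*\ka_{a_j}(\wt\be_j)+\ldots
=p^{d_j}\,q^*\ka_{a_j}(\wt\be_j)+\ldots$$

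The product of these lowest terms is $p^{\sum d_j}q^*\wt\eta$. By~\eqref{degsum_e}, it already has the top degree. Thus, only the degree~0 parts of the remaining factors matter. The Todd class contributes~1, and $\st^*\Th_t$ contributes the number in Proposition~\ref{Theta_prp}(2). By~\eqref{dim_e}, the virtual rank of~$N_{\cS_c}$ is
$$(p-1)\lr{c_1(X),A}-(n-3)(g'-g).$$
By the Lefschetz formula, the multiplicities of its eigenvalues depend only on $n$, $g$, $\lr{c_1(X),A}$, $c$, and the monodromies. The degree~0 part of $\ch_{\ga}(\la_{-1}N_{\cS_c}^*)$ is therefore constant on~$\cS_c$. It is a unit times $1-\ze$ raised to this rank.

Combining these observations with~\eqref{push_e}, we find that the contribution of~$\cS_c$ is $\ze^{ct}Z_c$ with
$$Z_c=\varepsilon_c'\,R\,\Lambda\;p^{2g-1+\sum d_j}\,(1-\ze)^{E+n(g'-g)-(p-1)\lr{c_1(X),A}}$$
for a unit $\varepsilon_c'\in\Z[\ze]$ independent of~$t$. By~\eqref{RH_e} and the choice of~$p$,
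$$\ord(Z_c)=2g-1+\sum_{j=1}^{\ell}d_j+n\Big(g-1+\frac m2\Big)-\lr{c_1(X),A}+\frac{E}{p-1}\,.$$
Substituting for $\sum d_j$ from~\eqref{degsum_e}, we obtain~\eqref{ord_e}.
\end{proof}

By~\eqref{Kaw_e} and Lemmas~\ref{unbal_lmm} and~\ref{bal_lmm},
$$\chi(\Xi_t)=\sum_{c=1}^{p-1}\ze^{ct}Z_c\in\Z\qquad\forall~t\in\Z.$$
It follows that
$$p\,Z_1=\sum_{t=0}^{p-1}\ze^{-t}\chi(\Xi_t)\in\Z[\ze],$$
and so $\ord(Z_1)\ge-1$. Since $2e_i\ge\deg\al_i$ and $b_i\ge0$, \eqref{ord_e} gives
$$\sum_{i=1}^m\big(\deg\al_i-n-2\big)\le10g+s-6+\frac{2E}{p-1}\,.$$
This holds for all sufficiently large primes~$p$, and $E$ does not depend on~$p$. We can thus drop the last term. Since $0<\ep_n\le1$ and $10g+s-6>0$, we conclude that
$$\w(\eta)\le10g+s-6.$$
This contradicts the assumption that $\eta$ is excessive and completes the proof of Theorem~\ref{main_thm}.

\begin{thebibliography}{99}

\bibitem{AMS} M.~Abouzaid, M.~McLean, and I.~Smith,
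{\it Gromov-Witten invariants in complex and Morava-local $K$-theories},
Geom.~Funct.~Anal.~34 (2024); arXiv/2307.01883.

\bibitem{ACV} D.~Abramovich, A.~Corti, and A.~Vistoli,
{\it Twisted bundles and admissible covers},
Comm.~Algebra 31 (2003), 3547--3618.

\bibitem{AB} M.~Atiyah and R.~Bott,
{\it A Lefschetz fixed point formula for elliptic complexes~II},
Ann.~of Math.~88 (1968), 451--491.

\bibitem{Cai} J.~Cai,
{\it The quartic threefold is symplectically irrational}, arXiv/2605.29143.

\bibitem{CM} K.~Cieliebak and K.~Mohnke,
{\it Symplectic hypersurfaces and transversality in Gromov-Witten theory},
J.~Symplectic Geom.~5 (2007), 281--356.

\bibitem{CG} T.~Coates and A.~Givental,
{\it Quantum Riemann-Roch, Lefschetz and Serre},
Ann.~of Math.~165 (2007), 15--53.

\bibitem{Fukaya} K.~Fukaya,
{\it Morse homotopy and its quantization},
in {\it Geometric Topology} (Athens, GA, 1993), 409--440, AMS, 1997.

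\bibitem{GT} A.~Givental and V.~Tonita,
{\it The Hirzebruch-Riemann-Roch theorem in true genus-0 quantum K-theory},
in {\it Symplectic, Poisson, and Noncommutative Geometry}, MSRI Publ.~62, 2014.

\bibitem{Hirschi} A.~Hirschi,
{\it Properties of Gromov-Witten invariants defined via global Kuranishi charts},
arXiv/2312.10625.

\bibitem{HS} A.~Hirschi and M.~Swaminathan,
{\it Global Kuranishi charts and a product formula in symplectic Gromov-Witten theory},
Selecta Math.~30 (2024); arXiv/2212.18560.

\bibitem{HLR} J.~Hu, T.-J.~Li, and Y.~Ruan,
{\it Birational cobordism invariance of uniruled symplectic manifolds},
Invent.~Math.~172 (2008), 231--275.

\bibitem{Kawasaki} T.~Kawasaki,
{\it The index of elliptic operators over $V$-manifolds},
Nagoya Math.~J.~84 (1981), 135--157.

\bibitem{Kollar} J.~Koll\'ar,
{\it Low degree polynomial equations: arithmetic, geometry and topology},
in {\it European Congress of Mathematics} (Budapest, 1996), Vol.~I, 255--288, Birkh\"auser, 1998.

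\bibitem{Liu} A.-K.~Liu,
{\it Some new applications of general wall crossing formula, Gompf's conjecture and its applications},
Math.~Res.~Lett.~3 (1996), 569--585.

\bibitem{Lu} G.~Lu,
{\it Gromov-Witten invariants and pseudo symplectic capacities},
Israel J.~Math.~156 (2006), 1--63.

\bibitem{McDuff} D.~McDuff,
{\it The structure of rational and ruled symplectic 4-manifolds},
J.~Amer.~Math.~Soc.~3 (1990), 679--712.

\bibitem{MS} D.~McDuff and D.~Salamon,
{\it A survey of symplectic 4-manifolds with $b^+=1$},
Turkish J.~Math.~20 (1996), 47--60.

\bibitem{MM} Y.~Miyaoka and S.~Mori,
{\it A numerical criterion for uniruledness},
Ann.~of Math.~124 (1986), 65--69.

\bibitem{Mori} S.~Mori,
{\it Projective manifolds with ample tangent bundles},
Ann.~of Math.~110 (1979), 593--606.

\bibitem{Mumford} D.~Mumford,
{\it Towards an enumerative geometry of the moduli space of curves},
in {\it Arithmetic and Geometry}, Vol.~II, 271--328, Birkh\"auser, 1983.

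\bibitem{OO} H.~Ohta and K.~Ono,
{\it Notes on symplectic 4-manifolds with $b_2^+=1$,~II},
Internat.~J.~Math.~7 (1996), 755--770.

\bibitem{Ruan} Y.~Ruan,
{\it Virtual neighborhoods and pseudo-holomorphic curves},
Turkish J.~Math.~23 (1999), 161--231.

\bibitem{SW} P.~Seidel and N.~Wilkins,
{\it Covariant constancy of quantum Steenrod operations},
J.~Fixed Point Theory Appl.~24 (2022).

\bibitem{TZ} M.~F.~Tehrani and A.~Zinger,
{\it Absolute vs.~relative Gromov-Witten invariants},
J.~Symplectic Geom.~14 (2016), 1189--1250.

\bibitem{Toen} B.~To\"en,
{\it Th\'eor\`emes de Riemann-Roch pour les champs de Deligne-Mumford},
K-Theory 18 (1999), 33--76.

\bibitem{Tseng} H.-H.~Tseng,
{\it Orbifold quantum Riemann-Roch, Lefschetz and Serre},
Geom.~Topol.~14 (2010), 1--81.

\end{thebibliography}
\end{document}
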